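\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title[A sharp criterion for stable ODE-type blowup]{A sharp criterion for stable ODE-type blowup in hyperbolic systems, and stable chaotic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for the stability of ODE-type blowup in quasilinear symmetric hyperbolic systems with a scaling symmetry. It holds in any number of spatial dimensions, with no symmetry assumptions on the solutions. Suppose that the normalized spatially homogeneous dynamics has a compact attractor, and let $\lambda$ be its top Lyapunov exponent in logarithmic time. If $\lambda<1$, then all nearby solutions blow up along a spacelike hypersurface, and at each point they obey an ODE up to errors of lower order. The estimate expressing this fails whenever $\lambda\geq 1$. The first main idea of the proof is to use the amplitude of the solution as a time coordinate, which yields a symmetric hyperbolic system with exponentially decaying speeds. The second is to derive energy estimates on balls that are much larger than the horizon, but much smaller than the scale on which the ODE creates structure. As corollaries, we obtain stable blowup along smooth hypersurfaces for $\Box\Phi=|\partial_t\Phi|^p$ for every $p>1$, and for quasilinear variants. We also show that every compact attractor, suitably slowed down, occurs as the stable blowup dynamics of a system of semilinear wave equations. For one such system, an open set of smooth data leads to chaotic blowup along a piece of spacelike hypersurface that is nowhere twice differentiable.
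\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many nonlinear hyperbolic equations have spatially homogeneous solutions that blow up because an ODE does. We ask when such a singularity survives perturbations that depend on $x$. This question has so far been answered one equation at a time. Speck \cite{Sp} answered it for a family of equations modeled on
\begin{equation}\label{E:SPECK}
\partial_t^2\Phi=\frac{1}{1+\partial_t\Phi}\Delta\Phi+(\partial_t\Phi)^2,
\end{equation}
by exploiting the vanishing of the wave speed at the singularity. He drew attention to the lack of a common theory of stable breakdown. He also pointed out three problems that his method does not reach:
\begin{itemize}
\item John's semilinear equation $\Box\Phi=(\partial_t\Phi)^2$, where $\Box:=\partial_t^2-\Delta$;
\item the nonlinearities $(\partial_t\Phi)^p$ with $p\neq2$;
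\item the stability of his solutions when \eqref{E:SPECK} is differentiated in time and the resulting equation is given free data.
\end{itemize}

Our main result is a single criterion that applies to scale-invariant symmetric hyperbolic systems in general. \emph{The criterion involves only the ODE}: the normalized homogeneous solutions must separate from one another more slowly than $(T-t)^{-1}$. The spatial part of the operator plays no role beyond being symmetric hyperbolic. Near the ODE solutions, the criterion gives stable blowup in all three of the above problems and in every dimension.

The normalized homogeneous solutions need not converge. They can be periodic or chaotic. The theorem therefore also produces stable singularities that are spacelike, local, and oscillatory, which are the three features of the Belinskii--Khalatnikov--Lifshitz picture \cite{BKL}. For such singularities, the blowup hypersurface can be fractal even though the data are smooth.

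\subsection{Paper outline}
\begin{itemize}
\item In the rest of Sect.~1, we define the class of systems, summarize the results, and discuss prior work.
\item In Sect.~\ref{S:SETUP}, we derive the evolution equations in level-set coordinates.
\item In Sect.~\ref{S:DATA}, we fix parameters and state the data and bootstrap assumptions.
\item In Sects.~\ref{S:ENERGY} and \ref{S:APRIORI}, we derive the energy identity and the a priori estimates.
\item In Sect.~\ref{S:LWP}, we recall the local theory and prove a continuation criterion.
\item In Sect.~\ref{S:MAIN}, we state and prove the main theorem.
\item In Sects.~\ref{S:SCALAR} and \ref{S:CHAOS}, we apply it to scalar wave equations and to chaotic blowup.
\end{itemize}

\subsection{The class of systems under study}
Let $d,m\geq1$ and let $\mathcal N\subset\R^m$ be open. We study systems on $\R^{1+d}$ of the form
\begin{equation}\label{E:SYS}
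A^\alpha(\theta)\,\partial_\alpha U=e^{\tau}F(\theta),\qquad U=(\tau,\theta)\in\R\times\mathcal N .
\end{equation}
The matrices $A^\alpha$ are smooth and symmetric, $A^0$ is positive definite, and $F$ is smooth. One should think of $e^\tau$ as the amplitude of the solution and of $\theta$ as its direction. Lemma~\ref{L:POLAR} and Remark~\ref{R:POLAR} show how symmetrizable systems with a scaling symmetry are put in this form.

Write $(A^0)^{-1}F=(b,f)\in\R\times\R^m$. Where $b>0$, the homogeneous solutions of \eqref{E:SYS} satisfy
\begin{equation}\label{E:ODE}
\frac{d\theta}{d\tau}=X_0(\theta):=\frac{f(\theta)}{b(\theta)},\qquad \frac{dt}{d\tau}=\frac{e^{-\tau}}{b(\theta)} .
\end{equation}
We denote the flow of $X_0$ by $\varphi_\tau$.

\begin{definition}[\textbf{Blowup attractors}]\label{D:ATTRACTOR}
A \emph{blowup attractor} is a nonempty compact set $K\subset\{b>0\}$ that is invariant under $\varphi_\tau$, is Lyapunov stable, and attracts all nearby points. Its \emph{exponent} is
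\[
\lambda:=\lim_{\tau\to\infty}\frac1\tau\log\max_{K}\|d\varphi_\tau\|,\qquad\text{and we set}\qquad \lambda_+:=\max\{\lambda,0\}.
\]
A \emph{background} is a homogeneous solution $\bar U=(\bar\tau,\bar\theta)$, with maximal interval $[0,\bar T)$, such that $\dist(\bar\theta(t),K)\to0$ as $t\uparrow\bar T$.
\end{definition}

The limit exists by subadditivity. By \eqref{E:ODE}, every background has $\bar T<\infty$ and $e^{\bar\tau}\asymp(\bar T-t)^{-1}$.

\begin{definition}[\textbf{ODE-type blowup}]\label{D:ODETYPE}
Let $0<\mu<1$ and $\delta>0$. Let $T\in C^1(\R^d)$, with $T$, $1/T$, and $\nabla T$ bounded and $T>0$. Let $U$ be a smooth solution on $\mathcal M:=\{0\leq t<T(x)\}$ such that $\theta(\mathcal M)$ is relatively compact in $\mathcal N$. Set
\[
s:=T(x)-t,\qquad D_j:=\partial_j+(\partial_jT)\partial_t .
\]
We say that $U$ has \emph{ODE-type blowup with parameters $(\mu,\delta)$} if the following hold uniformly on $\mathcal M$.
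\begin{itemize}
\item[(a)] (\textbf{Spacelike}) $A^0(\theta)-(\partial_jT)A^j(\theta)$ is positive definite.
\item[(b)] (\textbf{ODE rate}) $e^\tau\asymp s^{-1}$, and $\dist(\theta,K)\leq\delta$ when $s$ is small.
\item[(c)] (\textbf{Local}) $|D_jU|\lesssim s^{-\mu}$.
\end{itemize}
\end{definition}

For such a solution, \eqref{E:SYS} reads
\begin{equation}\label{E:LOCALODE}
\big\{A^0(\theta)-(\partial_jT)A^j(\theta)\big\}\partial_tU=e^\tau F(\theta)+\mathcal O(s^{-\mu}).
\end{equation}
Thus $|\partial U|\lesssim s^{-1}$. Along each line $x=\mathrm{const}$, the solution obeys the ODE associated with the tangent plane of $T$, up to a time-integrable error.

\subsection{Rough summary of the results and discussion of the proof}

\subsubsection{Rough summary of the results}
The precise statements are Theorem~\ref{T:MAIN}, Corollary~\ref{C:SCALAR}, Proposition~\ref{P:REALIZE}, and Theorem~\ref{T:CHAOS}.

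\begin{theorem}[\textbf{The stability criterion} (rough version)]
Let $K$ be a blowup attractor of \eqref{E:SYS} with exponent $\lambda$.

If $\lambda<1$ and $\lambda_+<\mu<1$, then all smooth data that are $\epsilon$-close in $C^N$ to a background, with $\epsilon$ small, lead to ODE-type blowup, and $|D_jU|\lesssim\epsilon s^{-\mu}$. The function $T$ is of class $C^\kappa$ for all $\kappa<1/\mu$, and it is $C^\infty$ if $\lambda<0$.

If $\lambda\geq1$, then the estimate $|D_jU|\lesssim\epsilon s^{-\mu}$ is false for every $\mu<1$.
\end{theorem}

\begin{theorem}[\textbf{Stable chaotic blowup} (rough version)]
For every $d\geq1$ and $\lambda>0$, there is a system
\[
\Box\phi^A=\Gamma^A_{BC}(\phi)\big\{\partial_t\phi^B\partial_t\phi^C-\nabla\phi^B\cdot\nabla\phi^C\big\}
\]
with smooth bounded coefficients that has a blowup attractor of exponent $\lambda$ carrying an Anosov flow.

If $\frac12<\lambda<1$, then for an open set of data, the following hold on a nonempty open subset of $\R^d$. The function $T$ has H\"older exponent exactly $1/\lambda<2$ at every point, and at almost every point the solution equidistributes over the attractor.

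If $\lambda\geq1$, then there are arbitrarily small smooth perturbations of a background that do not have ODE-type blowup, whatever constants one allows in Definition~\ref{D:ODETYPE}.
\end{theorem}

The second theorem shows that the threshold $\lambda=1$ is a real nonlinear transition, and that the regularity $1/\lambda$ cannot be improved in general.

\begin{remark}[\textbf{Scope}]
These are stability results in high regularity. They do not classify all singularities of any given equation. In particular, we do not decide whether ODE-type blowup is generic for large solutions of John's equation.
\end{remark}

\subsubsection{The main ideas behind the proof}
Suppose that one solves the ODE independently at each $x$. At time $s$ before the singularity, the result varies on the length scale $s^\lambda$. Signals can travel only a distance $\mathcal O(s)$ in the remaining time. When $\lambda<1$, they should therefore see an almost constant state.

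The first obstacle to proving this is that the blowup hypersurface is unknown and may be only slightly better than $C^1$. We cannot flatten it and then commute many derivatives. Instead we use the level sets of $\tau$, which are smooth. Their slope $\nu$, the direction $\Theta$, and the rescaled gradient $g=e^{-\tau}\nabla\Theta$ satisfy a system
\[
\partial_\tau Y=\cX(Y)+e^{-\tau}\cB^j(Y)\partial_jY,\qquad Y=(\Theta,\nu,g).
\]
This system is again symmetrizable, so no derivatives are lost. The linearization of $\cX$ is triangular, and its three diagonal blocks grow at the rates $\lambda$, $0$, and $\lambda-1$. In particular, $g$ decays when $\lambda<1$.

The second obstacle is that there is no fixed profile to linearize around. The solution need not stay close to the background or to any one ODE orbit. We therefore estimate only spatial derivatives, and we do so on balls of radius $e^{-\rho\tau}$ with $\lambda_+<\rho<1$. Since $\rho<1$, these balls shrink faster than signals travel, and the flux through their boundaries has a good sign. Since $\rho>\lambda_+$, the rescaled first derivatives decay by the ODE hypothesis. Each further derivative contributes an additional damping rate $\rho$ to the energy identity. At a sufficiently high order, this damping beats all of the linear error terms, whose size does not depend on the order.

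\subsection{Our results in the context of prior breakdown results}
We separate the relevant works into four classes.
\begin{enumerate}
\item (\textbf{Nonlinearities depending on the solution})
The study of blowup hypersurfaces for semilinear wave equations goes back to Caffarelli--Friedman \cite{CF}; see also \cite{Al}. Kichenassamy \cite{Ki} proved stability for the exponential nonlinearity. For the focusing power nonlinearity, the stability of ODE blowup was proved by Donninger--Sch\"orkhuber \cite{DS}, Merle--Zaag \cite{MZ}, and Ostermann \cite{Os}, among others, often at much lower regularity than ours. The closest work is that of Kadar--Li \cite{KL}. They proved the stability and regularity of the entire local blowup hypersurface for all powers and dimensions, using an inverse power of the solution as a time coordinate. They also anticipated similar results for equations such as John's.

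\item (\textbf{Derivative nonlinearities})
John \cite{Jo} proved by contradiction that all nontrivial compactly supported solutions of his equation blow up when $d=3$. After \cite{Sp}, stable blowup for quadratic semilinear equations was proved in one dimension by Ghoul--Liu--Masmoudi \cite{GLM}, Gough \cite{Go}, and Liu--Raees \cite{LR}. It was proved under radial symmetry by del Pino--Gough--Musso \cite{PGM}. For $|\partial_t\Phi|^p$ in one dimension, the regularity of the blowup curve was studied by Sasaki \cite{Sa} and Kaabi \cite{Ka}. Kaabi uses level sets of the velocity, and his system for their slope and a rescaled gradient is a one-dimensional instance of the $(\nu,g)$ equations in Proposition~\ref{P:REDUCED}. In these works, the normalized solution converges to a stationary profile.

\item (\textbf{Big Bang singularities})
Combining crude high-order energy estimates with sharp low-order ODE estimates is the strategy of Rodnianski--Speck \cite{RS} and Fournodavlos--Rodnianski--Speck \cite{FRS} near Kasner solutions. Ringstr\"om \cite{Ri} reduced linear wave equations on silent, possibly oscillatory, backgrounds to ODEs along causal curves. We borrow this general strategy. Einstein's equations are not treated here.

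\item (\textbf{Chaotic singularities})
Eggers--Fontelos \cite{EF} exhibited model PDEs with chaotic self-similar dynamics. They observed that neighboring points decorrelate when the Lyapunov exponent exceeds the exponent of the similarity length. Our threshold is a rigorous hyperbolic counterpart of that observation. Mailybaev \cite{Ma} found chaotic blowup numerically in shell models. The realization of prescribed flows in Sect.~\ref{S:CHAOS} is in the spirit of Tao's universality results \cite{Ta}.
\end{enumerate}

\subsection{Notation}
\begin{itemize}
\item Greek indices range over $0,\dots,d$, with $\partial_0=\partial_t$. Spatial indices range over $1,\dots,d$. Repeated indices are summed.
\item $\nabla^k$ is the array of spatial derivatives of order $k$.
\item $C^N$ is the uniform norm on $\R^d$, and $C_b^\infty$ is the space of smooth functions with all derivatives bounded.
\item $A\lesssim B$ and $A=\mathcal O(B)$ mean $|A|\leq CB$, while $A\asymp B$ means $A\lesssim B\lesssim A$.
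\end{itemize}

\section{Mathematical setup and the evolution equations}\label{S:SETUP}

\subsection{Systems with a scaling symmetry}

\begin{lemma}[\textbf{Polar form}]\label{L:POLAR}
Let $\mathsf B=\operatorname{diag}(\beta_0,\dots,\beta_m)$ with $\beta_0>0$. Consider a system
\[
\partial_tW+M^j(W)\partial_jW=G(W)
\]
with smooth coefficients on an $e^{\tau\mathsf B}$-invariant open subset of $\{W_0>0\}$. Assume that there is a smooth positive definite $\mathsf S(W)$ such that each $\mathsf SM^j$ is symmetric. Assume also that the system is scale-invariant:
\[
M^j(e^{\tau\mathsf B}W)=e^{\tau\mathsf B}M^j(W)e^{-\tau\mathsf B},\qquad G(e^{\tau\mathsf B}W)=e^\tau e^{\tau\mathsf B}G(W).
\]
Then the substitution $W=e^{\tau\mathsf B}(1,\theta)$ puts the system in the form \eqref{E:SYS}. Solutions with ODE-type blowup satisfy
\begin{equation}\label{E:WBOUNDS}
|W_i|\lesssim s^{-\beta_i},\qquad|\partial W_i|\lesssim s^{-\beta_i-1},\qquad|D_jW_i|\lesssim s^{-\beta_i-\mu}.
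\end{equation}

If in addition all $\beta_i>0$, $G_1=\dots=G_m=0$, and $G_0(1,0)>0$, then $K=\{0\}$ is a blowup attractor with $\lambda=-\min_{i\geq1}\beta_i<0$.
\end{lemma}

\begin{proof}
We have $\partial_\alpha W=e^{\tau\mathsf B}J\partial_\alpha U$, where $J(\dot\tau,\dot\theta):=\dot\tau\,\mathsf B(1,\theta)+(0,\dot\theta)$. This matrix is invertible because $\beta_0\neq0$. The system becomes
\[
J\partial_tU+M^j(1,\theta)J\partial_jU=e^\tau G(1,\theta),
\]
and multiplying by $J^{\top}\mathsf S(1,\theta)$ gives \eqref{E:SYS}. The bounds \eqref{E:WBOUNDS} follow from Definition~\ref{D:ODETYPE} and \eqref{E:LOCALODE}.

Under the additional assumptions, $b=G_0(1,\theta)/\beta_0$, and $e^{\beta_i\tau}\theta_i$ is constant for homogeneous solutions. Hence $d\theta_i/d\tau=-\beta_i\theta_i$.
\end{proof}

\begin{remark}[\textbf{Other amplitudes}]\label{R:POLAR}
A distinguished positive component is not needed. Let $\mathfrak a(W)>0$ be any smooth function of weight one. Adjoin an unknown $z$ of weight one with $\partial_tz=0$, and use $\mathfrak a(W)+z$ as the first component. The original solutions are those with $z=0$. The normalized variable $e^{-\tau}z$ decays at rate one, so $\lambda$ is merely replaced by $\max\{\lambda,-1\}$.
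\end{remark}

\subsection{The level-set coordinates}
Consider a region in which $\partial_t\tau>0$ and the level sets of $\tau$ are graphs $t=\tf(\tau,x)$. We define
\[
\Theta(\tau,x):=\theta(\tf(\tau,x),x),\qquad\nu_j:=\partial_j\tf,\qquad g_j:=e^{-\tau}\partial_j\Theta,\qquad Y:=(\Theta,\nu,g).
\]
Spatial derivatives of $\tf$ and $Y$ are always taken at fixed $\tau$, and those of $U$ at fixed $t$. The chain rule gives
\begin{equation}\label{E:CHAIN}
(\partial_\tau\tf)\,\partial_tU=(1,\partial_\tau\Theta),\qquad\partial_jU+\nu_j\partial_tU=e^\tau(0,g_j).
\end{equation}
We introduce the following functions of $Y$:
\begin{gather*}
A:=A^0(\Theta)-\nu_jA^j(\Theta),\qquad V=(V_0,V'):=A^{-1}\big\{F(\Theta)-A^j(\Theta)(0,g_j)\big\},\\
H:=1/V_0,\qquad X:=V'/V_0 .
\end{gather*}
They are smooth on the open set $\mathscr O:=\{A>0,\ V_0>0\}$, which contains $K\times\{0\}\times\{0\}$. Note that $X(\Theta,0,0)=X_0(\Theta)$. Subscripts such as $X_\Theta$ denote partial derivatives.

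\begin{proposition}[\textbf{The evolution equations}]\label{P:REDUCED}
Where $Y\in\mathscr O$, the system \eqref{E:SYS} is equivalent to
\begin{equation}\label{E:HODO}
\partial_\tau\tf=e^{-\tau}H(Y),\qquad\partial_\tau\Theta=X(Y).
\end{equation}
Its solutions satisfy
\begin{equation}\label{E:RED}
\partial_\tau Y=\cX(Y)+e^{-\tau}\cB^j(Y)\partial_jY,\qquad\cX:=\big(X,\ H_\Theta g_k,\ (X_\Theta-1)g_k\big),
\end{equation}
with $\cB^j$ smooth on $\mathscr O$. There is a smooth positive definite matrix $S(Y)$ on $\mathscr O$ such that each $S\cB^j$ is symmetric.
\end{proposition}

\begin{proof}
By \eqref{E:CHAIN}, the system \eqref{E:SYS} says that $\partial_tU=e^\tau V(Y)$, and this is \eqref{E:HODO}. We apply $\partial_k$ to \eqref{E:HODO} and use $\partial_k\nu_j=\partial_j\nu_k$ and $\partial_kg_j=\partial_jg_k$ to obtain
\begin{align*}
\partial_\tau\nu_k&=H_\Theta g_k+e^{-\tau}\big\{H_{\nu_j}\partial_j\nu_k+H_{g_j}\partial_jg_k\big\},\\
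\partial_\tau g_k&=(X_\Theta-1)g_k+e^{-\tau}\big\{X_{\nu_j}\partial_j\nu_k+X_{g_j}\partial_jg_k\big\}.
\end{align*}
This is \eqref{E:RED}. The matrix $\cB^j$ is block diagonal. It vanishes on the $\Theta$ component, and on each pair $(\nu_k,g_k)\in\R\times\R^m$ it acts by the same matrix $B^j$. Here $B^j(y,z)=(\dot H,\dot X)$ is the variation of $(H,X)$ when $(\nu_j,g_j)$ is varied in the direction $(y,z)$.

Define $\mathsf P(y,z):=(0,z)-yV$, which is invertible since $V_0\neq0$. Varying the relation $AV=F-A^j(0,g_j)$ gives $A\dot V=-A^j\mathsf P(y,z)$. Varying the relation $(1,X)=HV$ gives $\mathsf P(\dot H,\dot X)=H\dot V$. Hence $A\mathsf PB^j=-HA^j\mathsf P$, and so
\[
(\mathsf P^{\top}A\mathsf P)B^j=-H\,\mathsf P^{\top}A^j\mathsf P
\]
is symmetric. We let $S$ be the identity on the $\Theta$ component and $\mathsf P^{\top}A\mathsf P$ on each pair $(\nu_k,g_k)$.
\end{proof}

The map $\mathsf P$ plays the role of Alinhac's good unknown \cite{Al2}.

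\section{Assumptions on the initial data and bootstrap assumptions}\label{S:DATA}

Throughout Sects.~\ref{S:DATA}--\ref{S:APRIORI} we assume that $\lambda<1$.

\subsection{The parameters}
We set $\rho:=(1+\lambda_+)/2$ and fix $\delta_0\in(0,1)$ such that
\[
\mathscr C:=\{\dist(\Theta,K)\leq\delta_0,\ |\nu|\leq\delta_0,\ |g|\leq\delta_0\}\subset\mathscr O .
\]
Constants denoted by $C_*$ depend only on the system, $\mathscr C$, and $\rho$. The same is true of the integer $n_0$ fixed in \eqref{E:N0} below. We set $N:=n_0+d+3$.

Next we fix a background $\bar U$, a number $\delta>0$, and an exponent $\mu\in(\lambda_+,\rho)$. We also fix $\lambda'\in(\lambda,\mu]$, with $\lambda'<0$ if $\lambda<0$.

\begin{lemma}[\textbf{Pseudo-orbits}]\label{L:PSEUDO}
There exist $\delta_1\in(0,\delta_0)$ and $C>0$ with the following property. Let $Y:[\tau_1,\tau_2)\to\mathscr C$ be a continuous curve such that
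\[
\frac{d\Theta}{d\tau}=X(Y),\qquad\dist(\Theta(\tau_1),K)\leq\delta_1,\qquad|\nu|+|g|\leq\delta_1 .
\]
Then $\dist(\Theta,K)\leq\min\{\delta,\delta_0/2\}$ throughout. Moreover, the propagator of $dz/d\tau=X_\Theta(Y)z$ from time $\sigma$ to time $\tau\geq\sigma$ has norm at most $Ce^{\lambda'(\tau-\sigma)}$.
\end{lemma}

\begin{proof}
Choose $L$ with $\max_K\|d\varphi_L\|<e^{\lambda'L}$. By continuous dependence for ODEs, there is a $\delta'\leq\min\{\delta,\delta_0/2\}$ with the following property. On any interval of length $L$ on which $\dist(\Theta,K)\leq\delta'$ and $|\nu|+|g|\leq\delta'$, the propagator has norm at most $e^{\lambda'L}$. It therefore suffices to keep $\Theta$ within $\delta'$ of $K$.

A compact asymptotically stable set attracts a neighborhood uniformly. Hence there are $\delta''\leq\delta'/2$ and $L'>0$ such that orbits of $X_0$ starting within $\delta''$ of $K$ stay within $\delta'/2$ of $K$, and are within $\delta''/2$ of $K$ at time $L'$. We have $X(Y)=X_0(\Theta)+\mathcal O(\delta_1)$. If $\delta_1\leq\delta''$ is small enough, then by Gronwall's inequality, $\Theta$ stays within $\delta''/2$ of such an orbit for a time $L'$. The claim follows by induction over intervals of length $L'$.
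\end{proof}

We now fix $\tau_1>0$ so large that two conditions hold. First, $\bar\tau$ takes the value $\tau_1$ at exactly one time $\bar t_1$, and $\dist(\bar\theta,K)\leq\delta_1/2$ from then on. Second, for each of the finitely many constants $C_*$ that occur below,
\begin{equation}\label{E:TAU1}
C_*e^{-(1-\rho)\tau_1}\leq\tfrac12\min\{\delta_1,\delta\}.
\end{equation}
From now on, constants $C$ may depend on all of these choices. They do not depend on the data or on the bootstrap time, unless we say so.

\subsection{Assumptions on the data}
We assume that $U_0:=U|_{t=0}\in C_b^\infty$ satisfies
\begin{equation}\label{E:DATA}
\|U_0-\bar U(0)\|_{C^N}\leq\epsilon_0,\qquad\text{and we set}\qquad\epsilon:=\|\nabla U_0\|_{C^{N-1}}.
\end{equation}
The parameter $\epsilon_0$ is chosen last.

By Cauchy stability (Proposition~\ref{P:LWP}), if $\epsilon_0$ is small, then the solution exists on a slab extending past $\bar t_1$. There $U-\bar U=\mathcal O(\epsilon_0)$ and $\nabla U=\mathcal O(\epsilon)$, together with their spacetime derivatives up to order $n_0$. Since $\partial_t\bar\tau(\bar t_1)>0$, the implicit function theorem provides the level sets of $\tau$ near $\tau_1$, and
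\begin{equation}\label{E:LEVELDATA}
\begin{gathered}
|\tf(\tau_1,\cdot)-\bar t_1|\leq C\epsilon_0,\qquad\dist(\Theta(\tau_1,\cdot),K)\leq\delta_1,\\
\|(\nu,g)(\tau_1,\cdot)\|_{L^\infty}+\|\nabla Y(\tau_1,\cdot)\|_{C^{n_0-1}}\leq C\epsilon .
\end{gathered}
\end{equation}

\subsection{Bootstrap assumptions}
We assume that $(\tf,\Theta)$ solves \eqref{E:HODO} on $[\tau_1,\tau_{(Boot)})\times\R^d$, that it is of class $C_b^\infty$ on compact $\tau$-intervals, and that
\begin{equation}\label{E:BOOT}
Y\in\mathscr C,\qquad|\nabla Y|\leq e^{\mu\tau}.
\end{equation}
Since $g=e^{-\tau}\nabla\Theta$ and $\partial_\tau\nu=e^{-\tau}\nabla\{H(Y)\}$, it follows that
\begin{equation}\label{E:GNU}
|g|\leq e^{-(1-\mu)\tau},\qquad|\nu|+|g|\leq C\epsilon+C_*e^{-(1-\rho)\tau_1}\leq\delta_1 .
\end{equation}
Thus Lemma~\ref{L:PSEUDO} applies to $Y(\cdot,x)$ for each $x$. In particular, the first assumption in \eqref{E:BOOT} is strictly improved.

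\section{Energy identities}\label{S:ENERGY}

\subsection{Definitions}
Let $r=r(\tau):=e^{-\rho\tau}$. We control the solution with the scale-invariant quantities
\[
a(\tau):=r\|\nabla Y\|_{L^\infty(\R^d)},\qquad E_n(\tau):=\sup_{x_0\in\R^d}r^{n-d/2}\|\nabla^nY\|_{L^2(B_r(x_0))}.
\]
With $\gamma:=\rho-\mu\in(0,1)$, the bootstrap assumption gives $a\leq e^{-\gamma\tau}\leq1$.

\subsection{Basic energy identity}

\begin{lemma}[\textbf{Energy on shrinking balls}]\label{L:ENERGY}
Let $\partial_\tau Z=e^{-\tau}\cB^j(Y)\partial_jZ+D\cX(Y)Z+R$. Let $B=B_{r(\tau)}(x_0)$ have outer normal $\mathbf n$. Then
\begin{equation}\label{E:ENERGYID}
\begin{aligned}
\frac{d}{d\tau}\int_B\langle SZ,Z\rangle
&=\int_{\partial B}\big\langle(e^{-\tau}\mathbf n_jS\cB^j-\rho rS)Z,Z\big\rangle+2\int_B\langle SZ,R\rangle\\
&\quad+\int_B\big\langle\{\partial_\tau S-e^{-\tau}\partial_j(S\cB^j)+2SD\cX\}Z,Z\big\rangle .
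\end{aligned}
\end{equation}
Under \eqref{E:BOOT}, the boundary integral is nonpositive. The last integral is at most $2C_0\int_B\langle SZ,Z\rangle$, where $C_0$ depends only on the system and $\mathscr C$.
\end{lemma}

\begin{proof}
The identity follows from $dr/d\tau=-\rho r$, the symmetry of $S\cB^j$, and the divergence theorem. The boundary integral is nonpositive because $C_*e^{-\tau}\leq r$ by \eqref{E:TAU1}. Finally, $e^{-\tau}|\nabla Y|\leq1$ by \eqref{E:BOOT}, and so $\partial_\tau Y$ is bounded in terms of $\mathscr C$ by \eqref{E:RED}.
\end{proof}

We fix an integer $n_0$ such that
\begin{equation}\label{E:N0}
n_0>\tfrac d2+2,\qquad\big(n_0-\tfrac d2\big)\rho\geq C_0+1 .
\end{equation}

\section{A priori estimates}\label{S:APRIORI}

In this section we assume \eqref{E:DATA} and \eqref{E:BOOT}.

\subsection{The linearized flow}

\begin{lemma}[\textbf{Growth along the lines $x=\mathrm{const}$}]\label{L:PROP}
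Let $\mathcal U(\tau,\sigma)$ be the propagator of $\partial_\tau Z=D\cX(Y(\tau,x))Z$. For every $\mu'>0$ with $\mu'\geq\lambda'$, we have, uniformly in $x$,
\[
\|\mathcal U(\tau,\sigma)\|\leq C_{\mu'}e^{\mu'(\tau-\sigma)},\qquad\tau\geq\sigma\geq\tau_1 .
\]
\end{lemma}

\begin{proof}
Up to a matrix of size $\mathcal O(|g|)$, the matrix $D\cX(Y)$ is the triangular map
\[
(\dot\Theta,\dot\nu,\dot g)\longmapsto\big(X_\Theta\dot\Theta+X_\nu\dot\nu+X_g\dot g,\ \ H_\Theta\dot g_k,\ \ (X_\Theta-1)\dot g_k\big).
\]
Consider the triangular system with unit data at time $\sigma$. Lemma~\ref{L:PSEUDO} gives $|\dot g|\lesssim e^{(\lambda'-1)(\tau-\sigma)}$. Since $\lambda'<1$, it follows that $|\dot\nu|\lesssim1$. Duhamel's formula and Lemma~\ref{L:PSEUDO} then give $|\dot\Theta|\lesssim e^{\mu'(\tau-\sigma)}$. By \eqref{E:GNU}, the remaining matrix is integrable in $\tau$, so by Gronwall's inequality it changes only the constant.
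\end{proof}

\subsection{The main a priori estimates}

\begin{proposition}[\textbf{Improvement of the bootstrap assumptions}]\label{P:APRIORI}
We have
\begin{equation}\label{E:IMPROVED}
|\nabla Y|\leq C\epsilon e^{\mu\tau}.
\end{equation}
Moreover, for each $k\geq1$ there is a $C_k$, depending on the data but not on $\tau_{(Boot)}$, such that
\begin{equation}\label{E:CRUDE}
|\nabla^kY|\leq C_ke^{k\rho\tau}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Estimates on one ball.} Fix $\tau$ and $x_0$, and let $n\geq n_0$. We rescale $B_r(x_0)$ to the unit ball by $y=(x-x_0)/r$ and set $\Psi:=\nabla_yY$. Then $\|\Psi\|_{L^\infty(B_1)}\leq a$. By interpolation, $\|\Psi\|_{H^{n-1}(B_1)}\leq C_n(a+E_n)$. Sobolev embedding therefore gives
\begin{equation}\label{E:SOBOLEV}
r^k\|\nabla^kY\|_{L^\infty}\leq C_n(a+E_n),\qquad1\leq k<n-\tfrac d2 .
\end{equation}
For $l\geq2$ and $j_1+\dots+j_l\leq n-1$, the Gagliardo--Nirenberg--Moser inequality and the bound $a\leq1$ give
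\begin{equation}\label{E:MOSER}
\big\||\nabla_y^{j_1}\Psi|\cdots|\nabla_y^{j_l}\Psi|\big\|_{L^2(B_1)}\leq C_n\,a\,(a+E_n).
\end{equation}

\textbf{The top-order estimate.} We commute \eqref{E:RED} with a spatial derivative $\partial^I$ of order $n$. The function $Z=\partial^IY$ satisfies the equation in Lemma~\ref{L:ENERGY}. The remainder $R$ is a sum of products of a bounded function with $\nabla^{k_1}Y\cdots\nabla^{k_l}Y$, where $l\geq2$ and $k_i\geq1$. In each product, either $\sum k_i=n$, or $\sum k_i=n+1$ and there is an additional factor $e^{-\tau}\leq r$. In both cases $\sum(k_i-1)\leq n-1$, so \eqref{E:MOSER} yields
\[
r^{n-d/2}\|R\|_{L^2(B_r(x_0))}\leq C_n\,a\,(a+E_n).
\]
Let $\mathbb E^2:=r^{2n-d}\sum_{|I|=n}\int_{B_r(x_0)}\langle S\partial^IY,\partial^IY\rangle$. Lemma~\ref{L:ENERGY} and \eqref{E:N0} give
\[
\frac{d}{d\tau}\mathbb E\leq\big\{C_0-(n-\tfrac d2)\rho\big\}\mathbb E+C_na(a+E_n)\leq-\mathbb E+C_na(a+E_n).
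\]
We integrate and take the supremum over $x_0$ to obtain
\begin{equation}\label{E:TOP}
E_n(\tau)\leq C_ne^{-(\tau-\tau_1)}E_n(\tau_1)+C_n\int_{\tau_1}^\tau e^{-(\tau-\sigma)}a(a+E_n)\,d\sigma .
\end{equation}

\textbf{The first-order estimate.} Differentiating \eqref{E:RED} once gives
\[
\partial_\tau\nabla Y=D\cX(Y)\nabla Y+e^{-\tau}\mathcal O\big(|\nabla^2Y|+|\nabla Y|^2\big).
\]
By \eqref{E:SOBOLEV}, the last term is $\mathcal O\big(e^{(2\rho-1)\tau}(a+E_{n_0})\big)$. We apply Lemma~\ref{L:PROP} with $\mu'=\mu$. Since $e^{-\mu\tau}\|\nabla Y\|_{L^\infty}=e^{\gamma\tau}a$, we find that
\begin{equation}\label{E:LOW}
e^{\gamma\tau}a(\tau)\leq C\epsilon+C\int_{\tau_1}^\tau e^{-(1-\rho)\sigma}\,e^{\gamma\sigma}(a+E_{n_0})\,d\sigma .
\end{equation}

\textbf{Conclusion.} Let $\mathbb Q:=e^{\gamma\tau}(a+E_{n_0})$. We combine \eqref{E:LEVELDATA}, \eqref{E:TOP}, and \eqref{E:LOW}, and we use $\gamma<1$ and $a\leq e^{-\gamma\tau}$. This gives
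\[
\mathbb Q(\tau)\leq C\epsilon+C\int_{\tau_1}^\tau\big\{e^{-(1-\rho)\sigma}+e^{-\gamma\sigma}\big\}\mathbb Q(\sigma)\,d\sigma .
\]
Gronwall's inequality yields $\mathbb Q\leq C\epsilon$, which implies \eqref{E:IMPROVED}. For any $n\geq n_0$, inequality \eqref{E:TOP} is linear in $E_n$ and has the integrable coefficient $a$. Hence $E_n$ is bounded, and \eqref{E:CRUDE} follows from \eqref{E:SOBOLEV}.
\end{proof}

\subsection{Sharp estimates for the higher derivatives}
We now replace the auxiliary rate $\rho$ in \eqref{E:CRUDE} by the ODE rate. This step uses no further energy estimates.

\begin{proposition}[\textbf{Sharp growth rates}]\label{P:SHARP}
Let $0<\mu'\leq\mu$ and $\mu'\geq\lambda'$. Then for every $k\geq1$,
\[
|\nabla^kY|\leq C_ke^{k\mu'\tau},
\]
where $C_k$ depends on $\mu'$ and the data.
\end{proposition}

\begin{proof}
For $c\geq0$, let $f_c(k):=\max\{k\mu',k\rho-c\}$. This function of $k$ is convex and vanishes at $k=0$, so it is superadditive. Let $(\ast_c)$ be the statement that $|\nabla^kY|\lesssim_ke^{f_c(k)\tau}$ for all $k\geq1$. By \eqref{E:CRUDE}, $(\ast_0)$ holds. We will show that $(\ast_c)$ implies $(\ast_{c'})$, where $c':=c+\omega$ and $\omega:=(1-\rho)/2$. This suffices, since $f_c(k)=k\mu'$ for fixed $k$ and large $c$.

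Assume $(\ast_c)$. We write $\partial_\tau\nabla^kY=D\cX(Y)\nabla^kY+R_k+R_k'$, where $R_k':=e^{-\tau}\nabla^k(\cB^j\partial_jY)$. The term $R_k$ consists of products of at least two derivatives of $Y$, of total order $k$. In particular, $R_1=0$. By superadditivity,
\[
|R_k'|\lesssim e^{\{f_c(k+1)-1\}\tau}\leq e^{\{f_{c'}(k)-\omega\}\tau}.
\]

We now argue by induction on $k$, using Duhamel's formula and Lemma~\ref{L:PROP}. For $k=1$, we have $f_{c'}(1)\geq\mu'$, and the factor $e^{-\omega\tau}$ makes the Duhamel integral $\lesssim e^{f_{c'}(1)\tau}$. For $k\geq2$, the induction hypothesis and superadditivity give $|R_k|\lesssim e^{f_{c'}(k)\tau}$. Since $f_{c'}(k)\geq2\mu'>\mu'$, we conclude that $|\nabla^kY|\lesssim e^{f_{c'}(k)\tau}$.
\end{proof}

\section{Local well-posedness and continuation criteria}\label{S:LWP}

We use the following standard facts. They follow from Kato's theory in uniformly local Sobolev spaces \cite{Kat} and from the energy identity for differences of solutions.

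\begin{proposition}[\textbf{Local theory}]\label{P:LWP}
Consider \eqref{E:SYS}, or more generally a symmetric hyperbolic system whose coefficients also depend on $x$ in a $C_b^\infty$ fashion, with $A^0$ uniformly positive. Consider $C_b^\infty$ data with values in a compact subset of the state space.
\begin{enumerate}
\item There is a $C_b^\infty$ solution on a slab. It depends smoothly on parameters in the data.
\item Let $\bar U$ be a homogeneous solution of \eqref{E:SYS} on $[0,t_0]$, and let $N>\frac d2+2$. If \eqref{E:DATA} holds with $\epsilon_0$ small, then $U$ exists on $[0,t_0]\times\R^d$. Moreover, $U-\bar U=\mathcal O(\epsilon_0)$ in $H^N_{ul}$ and $\nabla U=\mathcal O(\epsilon)$ in $H^{N-1}_{ul}$.
\item Let $U$ and $\widetilde U$ be smooth solutions on a bounded region $\{0\leq t<\mathfrak f(x)\}$, where $\mathfrak f$ is Lipschitz and $A^0(\theta)-(\partial_j\mathfrak f)A^j(\theta)\geq0$ in the region. If they agree at $t=0$, then they agree in the region.
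\end{enumerate}
\end{proposition}

The last bound in (2) holds because $\nabla U$ solves a linear homogeneous symmetric hyperbolic system.

\begin{lemma}[\textbf{Continuation past a level set}]\label{L:CONT}
Assume \eqref{E:DATA}, and assume that \eqref{E:BOOT} holds with $\tau_{(Boot)}<\infty$. Then $(\tf,\Theta)$ extends as a $C_b^\infty$ solution of \eqref{E:HODO} to a larger $\tau$-interval.
\end{lemma}

\begin{proof}
By \eqref{E:CRUDE} and the equations, all derivatives of $(\tf,\Theta)$ are bounded. Hence these functions extend smoothly to $\tau_{(Boot)}$. Let $\tf_*:=\tf(\tau_{(Boot)},\cdot)$. Since $Y\in\mathscr C$, the matrix $A^0-(\partial_j\tf_*)A^j$ is uniformly positive on the graph of $\tf_*$. In the coordinates $(t-\tf_*(x),x)$, Proposition~\ref{P:LWP}(1) therefore extends $U$ to a slab above this graph. The extension is smooth across the graph, since the equation determines all transversal derivatives there. On the graph, $\partial_t\tau=e^\tau V_0$ is uniformly positive, so the level-set coordinates extend as well.
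\end{proof}

\section{The main theorem}\label{S:MAIN}

\begin{theorem}[\textbf{The stability criterion}]\label{T:MAIN}
Let $K$ be a blowup attractor of \eqref{E:SYS} with exponent $\lambda$.

\medskip
\noindent\underline{\textbf{Stability}}. Assume that $\lambda<1$. There is an integer $N$, depending only on the system and $K$, with the following property. For every background $\bar U$, every $\mu\in(\lambda_+,1)$, and every $\delta>0$, there exist $\epsilon_0,C>0$ such that each $U_0\in C_b^\infty$ satisfying \eqref{E:DATA} launches a solution that has ODE-type blowup with parameters $(\mu,\delta)$. This solution satisfies $|T-\bar T|\leq\delta$, $|\nabla T|\leq C\epsilon$, and
\begin{equation}\label{E:LOCALITY}
|D_jU|\leq C\epsilon e^{\mu\tau}\qquad\text{on }\mathcal M .
\end{equation}
It is unique in $\mathcal M$, and it has no continuous extension to any point of the graph of $T$.

\medskip
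\noindent\underline{\textbf{Regularity of the blowup hypersurface}}. For these solutions, $T\in C^\kappa(\R^d)$ for every $\kappa<1/\mu$. If $\lambda<0$, then $T\in C_b^\infty(\R^d)$.

\medskip
\noindent\underline{\textbf{Necessity}}. Conversely, let $0<\mu<1$ and let $N$ be any positive integer. Assume that for every background with $\bar U(0)\in\{0\}\times K$, there exist $\epsilon_0,C>0$ such that all $C_b^\infty$ data satisfying \eqref{E:DATA} lead to ODE-type blowup obeying \eqref{E:LOCALITY}. Then $\lambda\leq\mu$.
\end{theorem}

\begin{proof}
\textbf{Stability.} Decreasing $\mu$ only strengthens the conclusions, so we may assume that $\mu<\rho$. We choose the parameters as in Sect.~\ref{S:DATA}. If $\epsilon_0$ is small, then by \eqref{E:LEVELDATA}, the assumptions \eqref{E:BOOT} hold on some interval. They are strictly improved by \eqref{E:GNU}, Lemma~\ref{L:PSEUDO}, and \eqref{E:IMPROVED}. Lemma~\ref{L:CONT} and a continuity argument show that we can take $\tau_{(Boot)}=\infty$.

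We define
\begin{equation}\label{E:TFORMULA}
T(x):=\tf(\tau_1,x)+\int_{\tau_1}^\infty e^{-\tau}H(Y(\tau,x))\,d\tau .
\end{equation}
On $\mathscr C$, the function $H$ is bounded above and away from zero. Hence $T-\tf\asymp e^{-\tau}$, and the level sets with $\tau\geq\tau_1$ foliate the region $\{\tf(\tau_1,x)\leq t<T(x)\}$. Together with Lemma~\ref{L:PSEUDO}, this gives property (b) of Definition~\ref{D:ODETYPE}. It also shows that $\tau\to\infty$ at every point of the graph of $T$. By \eqref{E:LEVELDATA} and \eqref{E:TAU1},
\[
|T-\bar T|\leq C\epsilon_0+C_*e^{-\tau_1}\leq\delta .
\]

By \eqref{E:IMPROVED}, we can differentiate \eqref{E:TFORMULA} under the integral sign, and we obtain
\[
|\nabla T|\leq C\epsilon,\qquad|\nabla T-\nu|\leq C\epsilon e^{(\mu-1)\tau}.
\]
The first bound gives property (a). Uniqueness then follows from Proposition~\ref{P:LWP}(3), with $\mathfrak f$ the minimum of $T$ and a cone of small slope. In the foliated region, \eqref{E:CHAIN} and the equation $\partial_tU=e^\tau V$ give
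\[
D_jU=(0,\partial_j\Theta)+(\partial_jT-\nu_j)e^\tau V(Y)=\mathcal O(\epsilon e^{\mu\tau}).
\]
Below the foliated region, $\tau$ and $\partial_tU$ are bounded, while $\nabla U$ and $\nabla T$ are $\mathcal O(\epsilon)$. This proves \eqref{E:LOCALITY}, and with it property (c).

\medskip
\textbf{Regularity.} Let $\mu'$ be as in Proposition~\ref{P:SHARP}. That proposition and interpolation give $\|H(Y(\tau,\cdot))\|_{C^\kappa}\lesssim e^{\kappa\mu'\tau}$ for every $\kappa\geq0$. Thus \eqref{E:TFORMULA} converges in $C^\kappa$ whenever $\kappa\mu'<1$. We can always take $\mu'=\mu$. If $\lambda<0$, then $\lambda'<0$, and we can take $\mu'$ arbitrarily small.

\medskip
\textbf{Necessity.} We cover $K$ by finitely many of the balls of radius $\epsilon_0/2$ provided by the hypothesis. Then \eqref{E:LOCALITY} holds, with a single constant $C$, for all sufficiently small perturbations of any point of $\{0\}\times K$.

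Let $\theta_1\in K$, let $w\in\R^m$ be a unit vector, and let $\bar U$ be the background with data $(0,\theta_1)$. The lifespans of these backgrounds and their propagation speeds are uniformly bounded. We fix $\chi\in C_c^\infty(\R^d)$ equal to $1$ on a ball that contains the domain of dependence of the segment $[0,\bar T)\times\{0\}$ for every $\theta_1$. Let $U^\eta$ be the solution with data
\[
U^\eta_0=\big(0,\ \theta_1+\eta\,\chi(x)x^1w\big).
\]
For each $t<\bar T$ and small $\eta$, this solution is smooth up to time $t$, by Proposition~\ref{P:LWP}. In particular, its blowup hypersurface lies above time $t$.

The function $Z:=\partial_\eta\partial_1U^\eta|_{\eta=0}$ solves the linearization of \eqref{E:SYS} at $\bar U$, whose coefficients do not depend on $x$. Its data equal $(0,w)$ on the ball. By finite speed of propagation, $Z(t,0)$ solves the variational equation of the ODE. By \eqref{E:ODE}, this means that
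\[
Z(t,0)\in\big(0,\ d\varphi_{\bar\tau(t)}(\theta_1)w\big)+\R\,\big(1,X_0(\bar\theta(t))\big).
\]
On the other hand, \eqref{E:LOCALITY} implies that $\dist(\partial_1U^\eta,\R\,\partial_tU^\eta)\leq C|\eta|e^{\mu\tau}$. We divide by $|\eta|$ and let $\eta\to0$. Since $\partial_t\bar U$ is a nonzero multiple of $(1,X_0)$, and $X_0$ is bounded on $K$, we obtain
\[
|d\varphi_{\bar\tau}(\theta_1)w|\leq Ce^{\mu\bar\tau}.
\]
This holds for all $\bar\tau\geq0$, uniformly in $\theta_1$ and $w$. Hence $\lambda\leq\mu$.
\end{proof}

\begin{remark}[\textbf{Localization}]\label{R:LOCAL}
Suppose that the data are close to $\bar U(0)$ only on a ball $B_R$. We can cut off the perturbation and use Proposition~\ref{P:LWP}(3). The conclusions then hold in $\{|x|+\mathfrak ct<R-1\}$, where $\mathfrak c$ bounds the propagation speeds. Thus the theorem applies to compactly supported data and to perturbations in a Sobolev space of high order. By scaling, it also applies to any solution that, on some small ball, is close to a background after rescaling.
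\end{remark}

\section{Scalar wave equations with derivative nonlinearities}\label{S:SCALAR}

\begin{corollary}[\textbf{Stable blowup for derivative nonlinearities}]\label{C:SCALAR}
Let $d\geq1$, $p>1$, $v_0>0$, and $\beta:=1/(p-1)$. In each of the following cases, all $C_b^\infty$ data that are sufficiently close in $C^N$ to the stated constants lead to ODE-type blowup. The function $T$ is $C^\infty$, and the stated asymptotics hold for some $\gamma>0$.
\begin{enumerate}
\item The equation $\Box\Phi=Q(\partial\Phi)$, with data $\partial\Phi\approx(v_0,0)$. Here $Q$ is positively homogeneous of degree $p$ and smooth near the ray through $(1,0)\in\R^{1+d}$, and $Q(1,0)>0$. In this case,
\[
\partial_t\Phi=\left\{\frac{1-|\nabla T|^2}{(p-1)\,Q(1,-\nabla T)\,s}\right\}^{\beta}\big\{1+\mathcal O(s^\gamma)\big\}.
\]
\item The equation $\partial_t^2\Phi=(1+\partial_t\Phi)^{-q}\{\Delta\Phi+k(x)\}+(\partial_t\Phi)^p$ with $q>0$, with data $\partial\Phi\approx(v_0,0)$ and $k\approx0$. In this case,
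\[
\partial_t\Phi=\{(p-1)s\}^{-\beta}\big\{1+\mathcal O(s^\gamma)\big\}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
We write $v:=\partial_t\Phi$ and $P:=\nabla\Phi$. In both cases, the first-order system below preserves the condition that $P$ is a gradient, so it is equivalent to the wave equation.

(1) The system is $\partial_tv-\nabla\cdot P=Q(v,P)$, $\partial_tP-\nabla v=0$. It satisfies all of the hypotheses of Lemma~\ref{L:POLAR}, with every weight equal to $\beta$. Thus $\lambda<0$, and Theorem~\ref{T:MAIN} applies.

For the asymptotics, we use the identities
\begin{equation}\label{E:BOXID}
\begin{gathered}
\partial_t(P_j+v\,\partial_jT)=D_jv,\\
\Box\Phi=(1-|\nabla T|^2)\partial_tv-D_jP_j+(\partial_jT)D_jv .
\end{gathered}
\end{equation}
Let $0<\gamma<\min\{\beta,1-\mu\}$. The first identity and \eqref{E:WBOUNDS} give $P=-v\nabla T+\mathcal O(s^{-\beta+\gamma})$. Since $v\asymp s^{-\beta}$, the second identity then gives
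\[
(1-|\nabla T|^2)\partial_tv=v^pQ(1,-\nabla T)\{1+\mathcal O(s^\gamma)\}.
\]
We conclude by integrating $\partial_t(v^{1-p})$ up to the time $T(x)$.

(2) We introduce two additional unknowns $c_1$ and $c_2$, each with data $1$, and we consider the system
\[
\partial_tv=(v+c_1)^{-q}\{c_2\nabla\cdot P+k\}+v^p,\qquad\partial_tP=c_2\nabla v,\qquad\partial_t(c_1,c_2,k)=0 .
\]
It is symmetrized by $\operatorname{diag}\big((v+c_1)^q,1,\dots,1\big)$. It is scale-invariant if $(v,c_1,c_2,P,k)$ are given the weights
\[
\big(\beta,\ \ \beta,\ \ q\beta/2,\ \ \beta+q\beta/2,\ \ 1+\beta+q\beta\big).
\]
These are positive, so Lemma~\ref{L:POLAR} gives $\lambda<0$. The homogeneous solution with $v(0)=v_0$, $c_1=c_2=1$, $P=0$, and $k=0$ is a background, and Theorem~\ref{T:MAIN} applies. Finally, \eqref{E:WBOUNDS} gives $\partial_tv=v^p\{1+\mathcal O(s^{q\beta/2})\}$, which we integrate as before.
\end{proof}

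\begin{remark}[\textbf{The problems raised in} \cite{Sp}]
Part (1) includes $\Box\Phi=|\partial_t\Phi|^p$ for all $p>1$. For John's equation, it gives $\Phi=-(1-|\nabla T|^2)\log s+\mathcal O(1)$, up to an additive function of $x$. After a Lorentz transformation, and possibly the change $\Phi\to-\Phi$, part (1) applies to every nonzero quadratic form $Q$, since such a form cannot vanish on all timelike covectors.

Part (2) includes \eqref{E:SPECK}. It also covers the time-differentiated equation
\[
\partial_t\big\{(1+v)(\partial_tv-v^2)\big\}=\Delta v
\]
with free data $(v,\partial_tv)\approx(v_0,v_0^2)$. To see this, take $P|_{t=0}=0$ and $k=(1+v)(\partial_tv-v^2)|_{t=0}$. Thus the ODE solutions are stable for that equation too.
\end{remark}

\section{Stable chaotic blowup}\label{S:CHAOS}

\subsection{Realizing a prescribed flow}
Let $\cV\in C_c^\infty(\R^l;\R^l)$. Let $h:\R^l\to(0,\infty)$ be smooth and constant outside a compact set, and let $\ell:=\log h$. We write $Q_0(\phi,\psi):=\partial_t\phi\,\partial_t\psi-\nabla\phi\cdot\nabla\psi$. For $(u,\vartheta)\in\R\times\R^l$, we consider the system
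\begin{equation}\label{E:WAVESYS}
\begin{aligned}
\Box u&=Q_0(u,u)-Q_0(u,\ell(\vartheta)),\\
\Box\vartheta&=\cV(\vartheta)\,Q_0(u,u)+Q_0(u,\cV(\vartheta))-Q_0(\vartheta,\ell(\vartheta)).
\end{aligned}
\end{equation}
It is Lorentz invariant, and its nonlinearities are null forms with smooth bounded coefficients. With $v:=\partial_tu$ and $w:=\partial_t\vartheta$, its homogeneous solutions satisfy
\begin{equation}\label{E:WAVEODE}
\partial_t(hv)=hv^2,\qquad\partial_t\{h(w-\cV v)\}=0 .
\end{equation}

\begin{proposition}[\textbf{Every attractor occurs}]\label{P:REALIZE}
Let $\Sigma$ be a compact, invariant, asymptotically stable set of $\cV$, with exponent $\lambda_\Sigma$ defined as in Definition~\ref{D:ATTRACTOR}. Where $v>0$, the system \eqref{E:WAVESYS} can be written in the form \eqref{E:SYS}, with $\tau=\log(hv)$. The set $K=\Sigma\times\{0\}$ is a blowup attractor with exponent $\max\{\lambda_\Sigma,-1\}$, and the flow on $K$ is that of $\cV$. Every solution of \eqref{E:WAVESYS} with ODE-type blowup satisfies
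\begin{equation}\label{E:FOLLOW}
\partial_t\tau=v+\mathcal O(s^{-\mu}),\qquad\partial_t\vartheta=\cV(\vartheta)\,v+\mathcal O(s^{-\mu}).
\end{equation}
\end{proposition}

\begin{proof}
With $P:=\nabla u$ and $\Pi:=\nabla\vartheta$, the system is semilinear and symmetric hyperbolic in $(v,w,P,\Pi,\vartheta)$. It is scale-invariant if $\vartheta$ has weight $0$ and the other unknowns have weight $1$. These properties persist when $(v,w)$ is replaced by $(hv,h(w-\cV v))$. Lemma~\ref{L:POLAR} then gives \eqref{E:SYS}, with
\[
\theta=(\vartheta,y),\qquad y:=e^{-\tau}\big(h(w-\cV v),P,\Pi\big).
\]
For homogeneous solutions of the first-order system, $P$ and $\Pi$ are constant, and \eqref{E:WAVEODE} holds up to terms quadratic in $(P,\Pi)$. Hence
\[
b=\frac1h+\mathcal O(|y|^2),\qquad\frac{d\vartheta}{d\tau}=\cV(\vartheta)+\mathcal O(|y|),\qquad\frac{dy}{d\tau}=-y+\mathcal O(|y|^2).
\]
Thus small values of $y$ decay exponentially, and the argument of Lemma~\ref{L:PSEUDO} keeps $\vartheta$ near $\Sigma$. The $\omega$-limit set of a nearby orbit is a compact invariant subset of $\{y=0\}$ that lies in the basin of $\Sigma$, so it lies in $K$. The linearized flow on $K$ is triangular, which gives the exponent.

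Now consider a solution with ODE-type blowup. By \eqref{E:WBOUNDS} and the first identity in \eqref{E:BOXID}, we have $P=-v\nabla T+\mathcal O(s^{-\mu})$ and $\Pi=-w\nabla T+\mathcal O(s^{-\mu})$. Using also the second identity, we find that for any two components $\phi,\psi$ of $(u,\vartheta)$,
\begin{align*}
\Box\phi&=(1-|\nabla T|^2)\partial_t^2\phi+\mathcal O(s^{-1-\mu}),\\
Q_0(\phi,\psi)&=(1-|\nabla T|^2)\partial_t\phi\,\partial_t\psi+\mathcal O(s^{-1-\mu}).
\end{align*}
By property (a), $\sup|\nabla T|<1$, so we can divide out the common factor. Hence \eqref{E:WAVEODE} holds up to errors $\mathcal O(s^{-1-\mu})$. We obtain \eqref{E:FOLLOW} by dividing the first equation by $hv\asymp s^{-1}$ and integrating the second.
\end{proof}

Multiplying $\cV$ by a small positive constant makes $\lambda_\Sigma<1$. By Theorem~\ref{T:MAIN}, every compact attractor, suitably slowed down, therefore governs the blowup of an open set of solutions to a system of the form \eqref{E:WAVESYS}.

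\subsection{An Anosov example}
Let $\mathsf A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\Lambda>1$ and $\Lambda^{-1}$. We write $z\in\R^2$ as $z=\xi\mathbf e_++\zeta\mathbf e_-$, where $\mathbf e_\pm$ are eigenvectors whose first components equal $1/(2\pi)$. Given $\lambda>0$, we define $L$ by $e^{\lambda L}=\Lambda$. Let
\[
\Sigma:=\big(\R^2/\Z^2\times\R\big)\big/\big\{(z,\sigma+L)\sim(\mathsf Az,\sigma)\big\}.
\]
We denote the points of this compact manifold by $[\xi,\zeta,\sigma]$. The frame
\begin{equation}\label{E:FRAME}
e^{-\lambda\sigma}\partial_\xi,\qquad e^{\lambda\sigma}\partial_\zeta,\qquad\partial_\sigma
\end{equation}
descends to $\Sigma$. It shows that $\partial_\sigma$ generates an Anosov flow with exponent $\lambda$. We fix a nonzero $\chi\in C_c^\infty((0,L);[0,1])$ and define
\[
h_0:=2+\sum_{n\in\Z}\chi(\sigma-nL)\cos(\Lambda^n\xi+\Lambda^{-n}\zeta).
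\]
The $n$th phase is $2\pi$ times the first component of $\mathsf A^nz$. Hence $h_0$ descends to $\Sigma$, and $1\leq h_0\leq3$.

We embed $\Sigma$ in some $\R^l$ and identify a tubular neighborhood with a disc bundle in the normal bundle, with projection $\varpi$. In this neighborhood, we set $h:=h_0\circ\varpi$. We let $\cV$ be the horizontal lift of $\partial_\sigma$ for the normal connection, minus the radial vectorfield of the fibers. Then $d\varpi(\cV)=\partial_\sigma$, and the flow of $\cV$ contracts the distance to $\Sigma$ at rate one. We extend $h$ and $\cV$ to $\R^l$ as required above.

By Proposition~\ref{P:REALIZE}, the system \eqref{E:WAVESYS} has a blowup attractor with exponent $\lambda$. Let $\bar U$ be the background with $\tau=0$, $\vartheta=[0,0,0]$, and $y=0$ at $t=0$.

\begin{theorem}[\textbf{Chaotic blowup and sharpness of the threshold}]\label{T:CHAOS}
Let $d\geq1$, and consider this system.
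\begin{enumerate}
\item Let $\frac12<\lambda<1$. Every $C^N$ neighborhood of $\bar U(0)$ contains a nonempty open set of smooth data for \eqref{E:WAVESYS} whose solutions have ODE-type blowup with $\nabla T\in C^{1/\lambda-1}$. For each of them, there is a nonempty open set $\Omega\subset\R^d$ with the following properties.
\begin{itemize}
\item There is no $x_0\in\Omega$ at which
\begin{equation}\label{E:TOOSMOOTH}
T(x)-T(x_0)-\nabla T(x_0)\cdot(x-x_0)=o(|x-x_0|^{1/\lambda}).
\end{equation}
In particular, $T$ is nowhere twice differentiable in $\Omega$.
\item For almost every $x\in\Omega$, the curve $\tau\mapsto\vartheta(\tf(\tau,x),x)$ converges to $\Sigma$ and equidistributes with respect to the volume $d\xi\,d\zeta\,d\sigma$.
\end{itemize}
\item Let $\lambda\geq1$. There are a $\delta>0$ and data for \eqref{E:WAVESYS}, arbitrarily close to $\bar U(0)$ in $C_b^\infty$, whose solutions do not have ODE-type blowup with parameters $(\mu,\delta)$ for any $\mu<1$.
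\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Test data.} Let $\Xi\subset\R$ be the countable group of $\xi$-coordinates of points of $\Z^2$. We choose an arbitrarily small $\xi_*$ such that $\Lambda^j\xi_*\notin\Xi$ for all $j\in\Z$. We fix a cutoff $\chi_1\in C_c^\infty(\R^d)$ that equals $0$ on a ball $B_4(x_1)$ and $1$ on a ball $B_4(x_2)$. We prescribe the data
\[
u=0,\qquad\vartheta=[\xi_*\chi_1(x),0,0],\qquad v=1/h,\qquad w=\cV v .
\]
On each of the two balls the data are homogeneous, with lifespan $\int_0^\infty e^{-\tau}h\,d\tau\leq3$. By finite speed of propagation, $\vartheta=[0,0,\tau]$ on the line $x=x_1$, and $\vartheta=[\xi_*,0,\tau]$ on the line $x=x_2$.

Consider any lifts of these two curves to the universal cover of $\Sigma$. Their $\xi$-coordinates are constant. The first lies in $\Xi$, and the second lies in $\Lambda^j\xi_*+\Xi$ for some $j$. Therefore:
\begin{equation}\label{E:DIFFER}
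\text{in any lift, $\xi$ takes different constant values over $x_1$ and over $x_2$.}
\end{equation}

\medskip
\textbf{Proof of (2).} We choose $\delta$ so that the $\delta$-neighborhood of $\Sigma$ lies well inside the tubular neighborhood. Suppose that the test data lead to ODE-type blowup with parameters $(\mu,\delta)$. For small $s_0$, we lift $\varpi(\vartheta)$ on the simply connected region $\{0<s<s_0\}$ to functions $(\xi,\zeta,\sigma)$.

By \eqref{E:FOLLOW}, $\partial_t(\sigma-\tau)=\mathcal O(s^{-\mu})$. Hence $\sigma=-\log s+\mathcal O(1)$ over the segment $[x_1,x_2]$. By \eqref{E:FRAME} and property (c), we have there
\[
|D_j\xi|\lesssim e^{-\lambda\sigma}|D_j\vartheta|\lesssim s^{\lambda-\mu}\longrightarrow0 .
\]
Since $D_j$ is the $x^j$-derivative at fixed $s$, this contradicts \eqref{E:DIFFER}.

\medskip
\textbf{Proof of (1), Step 1: asymptotics.} We apply Theorem~\ref{T:MAIN} with $\delta$ small and $\mu$ slightly larger than $\lambda$, and we work in the coordinates $(\tau,x)$. We lift $\varpi(\vartheta)$ to functions $(\xi,\zeta,\sigma)$, which are of class $C_b^\infty$ at $\tau=\tau_1$. We define error terms by
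\[
\partial_\tau\xi=e^{-\lambda\sigma}\mathcal E_1,\qquad\partial_\tau\zeta=e^{\lambda\sigma}\mathcal E_2,\qquad\partial_\tau\sigma=1+\mathcal E_3,\qquad H=h_0(\xi,\zeta,\sigma)+\mathcal E_4 .
\]
Since $H=e^\tau/\partial_t\tau$ and $e^\tau=hv$, the estimates \eqref{E:FOLLOW} give $|\mathcal E_i|\lesssim e^{-(1-\mu)\tau}$. Each $\mathcal E_i$ is a smooth function of $Y$, so Proposition~\ref{P:SHARP} gives $|\nabla^4\mathcal E_i|\lesssim e^{4\mu\tau}$. Set $\gamma_0:=(1-\lambda)/4<\lambda$. If $\mu$ is close enough to $\lambda$, then interpolation yields
\[
|\nabla^j\mathcal E_i|\lesssim e^{\{j\mu-(1-\mu)/2\}\tau}\leq e^{(j\lambda-\gamma_0)\tau},\qquad j=0,1,2 .
\]
We integrate the equation for $\sigma$ first, and then those for $\xi$ and $\zeta$. This produces a bounded continuous function $\sigma_\infty$ and a function $\xi_\infty\in C^1$ with bounded gradient such that
\begin{equation}\label{E:ASYMP}
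\begin{gathered}
|\sigma-\tau-\sigma_\infty|+e^{\lambda\tau}|\xi-\xi_\infty|+e^{-\lambda\tau}|\zeta|+|\nabla\xi-\nabla\xi_\infty|\lesssim e^{-\gamma_0\tau},\\
|\nabla^j\sigma|+e^{-\lambda\tau}|\nabla^j\zeta|\lesssim e^{(j\lambda-\gamma_0)\tau}\quad(j=1,2),\qquad|\nabla^2\xi|\lesssim e^{(\lambda-\gamma_0)\tau}.
\end{gathered}
\end{equation}
On the support of the $n$th term of $h_0$, we have $\Lambda^n\asymp e^{\lambda\tau}$. Hence
\begin{equation}\label{E:HBOUNDS}
|\nabla^j\{H(Y)\}|\lesssim e^{j\lambda\tau},\qquad j=0,1,2 .
\end{equation}
From \eqref{E:TFORMULA}, we conclude that for $|x-x'|\leq1$,
\begin{align*}
|\nabla T(x)-\nabla T(x')|&\lesssim|x-x'|+\int_0^\infty e^{-\tau}\min\{e^{\lambda\tau},|x-x'|e^{2\lambda\tau}\}\,d\tau\\
&\lesssim|x-x'|^{1/\lambda-1}.
\end{align*}

We set $\Omega:=\{\nabla\xi_\infty\neq0\}$. For the test data, $\xi_\infty(x_1)\neq\xi_\infty(x_2)$ by \eqref{E:DIFFER}. This inequality persists for nearby data, for the following two reasons. The bound $|\xi-\xi_\infty|\lesssim e^{-\lambda\tau}$ is uniform in the data, since it uses only the uniform constants of Theorem~\ref{T:MAIN}. On bounded $\tau$-intervals, $Y$ depends continuously on the data, locally uniformly in $x$, by \eqref{E:BOOT} and the energy estimate for differences of solutions of \eqref{E:RED}. Thus $\Omega\neq\emptyset$ for an open set of data.

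\medskip
\textbf{Step 2: equidistribution.} By \eqref{E:FOLLOW} and the normal contraction of $\cV$, the distance from $\vartheta$ to $\Sigma$ tends to zero. By \eqref{E:ASYMP} and \eqref{E:FRAME}, the curve $\vartheta$ is then asymptotic to the orbit $[\xi_\infty(x),0,\tau+\sigma_\infty(x)]$. This orbit equidistributes in $\Sigma$ if the $\mathsf A$-orbit of $\xi_\infty(x)\mathbf e_+$ equidistributes in $\R^2/\Z^2$.

Since $\mathsf A$ is ergodic, the points whose forward orbits equidistribute form a set of full measure. This set is invariant under translations along the contracting direction $\mathbf e_-$. By Fubini's theorem, it contains $\xi\mathbf e_+$ for almost every $\xi\in\R$. Finally, $\xi_\infty$ is a $C^1$ submersion on $\Omega$, so preimages in $\Omega$ of null sets are null.

\medskip
\textbf{Step 3: roughness.} We adapt the classical frequency-localization argument for Weierstrass functions. Let $x_0\in\Omega$, and choose $\mathbf e\in\R^d$ with $\mathbf e\cdot\nabla\xi_\infty(x_0)=1$. Choose a Schwartz function $\psi$ on $\R$ such that $\int\psi(\varrho)e^{ik\varrho}\,d\varrho$ equals $2$ at $k=1$ and vanishes for $k\notin(\Lambda^{-1},\Lambda)$. In particular, $\psi$ annihilates affine functions. We define
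\begin{align*}
I_n&:=\int_\R T(x_0+\Lambda^{-n}\varrho\,\mathbf e)\,\psi(\varrho)\,d\varrho,\\
J_n(\eta)&:=\int_\R H\big(Y(nL+\eta,\ x_0+\Lambda^{-n}\varrho\,\mathbf e)\big)\,\psi(\varrho)\,d\varrho .
\end{align*}
By \eqref{E:TFORMULA}, and since $\tf(\tau_1,\cdot)\in C_b^\infty$,
\[
e^{nL}I_n=\mathcal O(e^{nL}\Lambda^{-2n})+\int_{\tau_1-nL}^\infty e^{-\eta}J_n(\eta)\,d\eta .
\]
The first term tends to zero, since $2\lambda>1$. Taylor's theorem and \eqref{E:HBOUNDS} give $|J_n(\eta)|\lesssim\min\{1,e^{2\lambda\eta}\}$, and this bound is integrable against $e^{-\eta}\,d\eta$ on $\R$.

Fix $(\eta,\varrho)$. By \eqref{E:ASYMP} and the differentiability of $\xi_\infty$, the value of $H$ in the definition of $J_n$ equals
\[
2+\sum_{j\in\Z}\chi\big(\eta+\sigma_\infty(x_0)-jL\big)\cos\big(\Lambda^{n+j}\xi_\infty(x_0)+\Lambda^j\varrho\big)+o(1)
\]
as $n\to\infty$. Only the term with $j=0$ survives integration against $\psi$. By dominated convergence in $\varrho$,
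\[
e^{-i\Lambda^n\xi_\infty(x_0)}J_n(\eta)\longrightarrow\chi(\eta+\sigma_\infty(x_0)).
\]
By dominated convergence in $\eta$, and since $e^{nL}=\Lambda^{n/\lambda}$,
\[
\lim_{n\to\infty}\Lambda^{n/\lambda}|I_n|=\int_\R e^{-\eta}\chi(\eta+\sigma_\infty(x_0))\,d\eta>0 .
\]
On the other hand, the left-hand side of \eqref{E:TOOSMOOTH} is $\mathcal O(|x-x_0|^{1/\lambda})$ on all of $\R^d$, by Step 1 and the boundedness of $\nabla T$. If \eqref{E:TOOSMOOTH} held, then dominated convergence would give $\Lambda^{n/\lambda}I_n\to0$. This contradiction completes the proof.
\end{proof}

\end{document}
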